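# Deterministic Subquadratic Approximation of Edit Distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give two deterministic approximation algorithms for the edit distance of strings of total length $N$. The first has approximation factor $3+o(1)$ and runs in $N^{2-\Omega(1/\log\log N)}$ time. The second has approximation factor $O(\log\log N)$ and runs in $O(N^{2-\delta})$ time for an absolute constant $\delta>0$. Both replace random sampling by a low-rank matrix that separates close pairs of substrings from distant ones. A constant factor in truly subquadratic deterministic time remains open. For metric weights given by an oracle, we observe that it is impossible.

## 1 Introduction

The edit distance $\mathsf{ed}(X,Y)$ counts the fewest insertions, deletions, and substitutions of letters that turn a string $X$ into a string $Y$. Put $N:=|X|+|Y|$. Dynamic programming computes the distance in $O(N^2)$ time [WF74], and in $O(Nk)$ time if it is at most $k$ [Ukk85]. Unless the Strong Exponential Time Hypothesis fails, no exact algorithm is *truly subquadratic*, that is, runs in $O(N^{2-\delta})$ time for a constant $\delta>0$ [BI15].

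Randomized approximation has been very successful. After a polylogarithmic factor in nearly linear time [AKO10], Chakraborty, Das, Goldenberg, Koucký, and Saks [CDGKS18] reached a constant factor in truly subquadratic time. The factor was lowered to $3+\varepsilon$ [And20, GRS20], and Gorbachev [Gor26] obtained exactly $3$. Andoni and Nosatzki [AN20] achieved a constant factor in $N^{1+\delta}$ time. Mao and Rubinstein [MR26] gave a $(1+\varepsilon)$-approximation in $N^2/2^{\log^{\Omega(1)}N}$ time, and a recent preprint [OAI26] gives one in $N^{1+o(1)}$ time.

All these approximation algorithms depend on randomness. To our knowledge, the published deterministic algorithms with truly subquadratic running time lose a polynomial factor; see [LV88, BES06, KS23]. Gorbachev [Gor26, Open Question 4] asks for a deterministic constant-factor approximation in truly subquadratic time. We do not settle this question. We come within a factor of $\log\log N$ of it, and this factor can be placed either in the exponent or in the approximation ratio.

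**Sketch of the obstacle.** The constant-factor algorithms cut $X$ into blocks and compare them with substrings of $Y$. Blocks with many close substrings are routed through a few *centers*. The remaining blocks have few close substrings, and a random sample of these blocks reveals where the optimal alignment runs. Centers can be chosen greedily, but a fixed sample of blocks may be useless. A deterministic algorithm has to find a sparse set of close pairs without examining most pairs.

**How a low-rank matrix replaces the sample.** We maintain low-rank matrices indexed by blocks and substrings. Our updates keep these matrices large on every pair at distance at most $k$, although we do not know which pairs these are, and they reduce the total squared norm. Once the norm is small, the close pairs are among the few large entries, and rectangular matrix multiplication finds them.

When no update applies, one matrix $Q$ behaves, up to an error of small operator norm, like a combination of close pairs. Then $QQ^{\mathsf T}Q$ behaves *entry by entry* like a combination of paths of three close pairs. It therefore nearly vanishes on almost all pairs at distance above $(3+\varepsilon)k$, and its large entries certify approximate distances. This argument needs a short local proof of the triangle inequality, which we express as a game.

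**Theorem 1.1 (Factor three).** *There is a deterministic algorithm that, given strings $X$ and $Y$ of total length $N$, runs in $N^{2-\Omega(1/\log\log N)}$ time and returns an alignment of cost at most $(3+1/\log N)\,\mathsf{ed}(X,Y)$.*

### 1.1 Truly Subquadratic Time

The game for blocks of length $w$ has size $w^{O(\log\log N)}$, which limits Theorem 1.1 to $w=N^{O(1/\log\log N)}$. To reach longer blocks, we work in stages, and the centers of one stage serve as the letters of the next. Composing approximations directly would multiply the losses. We arrange for them to add.

**Theorem 1.2 (Tradeoff).** *There is a deterministic algorithm that, given strings $X$ and $Y$ of total length $N$ and an integer $1\le J\le\log\log N$, runs in $N^{2-\Omega(J/\log\log N)}$ time and returns an alignment of cost at most $(14J+4)\,\mathsf{ed}(X,Y)$. In particular, edit distance has a deterministic $O(\log\log N)$-approximation in truly subquadratic time.*

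**Origins of the tools.** Blocks, centers, and shortcuts come from [CDGKS18, And20]. Our games are a four-player variant of Karchmer–Wigderson games [KW90]. Recursion on rounded split points and budgets appears in small-space algorithms for edit distance [CFH+21]. The norm-reducing iteration combines the perceptron argument with the weak regularity method of Frieze and Kannan [FK99]. That a matrix product turns weak closeness into entrywise closeness is familiar from graph limits [LS07]. Finding outlying entries by grouping and matrix multiplication follows Valiant [Val15]; see also [ACW16].

### 1.2 What Fails for Metric Weights?

The randomized algorithms extend to any metric cost function given by an oracle [DKK26, MTW26, Gor26]. A standard adversary argument shows that deterministic algorithms cannot. So our algorithms must use more than the metric axioms for distances between blocks.

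**Proposition 1.3 (Oracle lower bound).** *Let $\alpha\ge1$ and $n\ge 8\alpha$. A deterministic $\alpha$-approximation algorithm for metric-weighted edit distance makes at least $n^2/(32\alpha^2)$ oracle queries on some instance with $|X|=|Y|=n$.*

### 1.3 Open Questions

1. **Removing the last $\log\log N$.** Is there a game as in Lemma 3.3 whose size is polynomial in $w$ and $|\mathcal F|$, with some constant in place of $3+\varepsilon$? Section 3 would then give a constant factor in truly subquadratic time.
2. **A reasonable exponent.** Our constant $\delta$ is tiny, and we have not tried to optimize it.
3. **Factors below three.** Our method uses paths of length three. A deterministic $(1+o(1))$-approximation in truly subquadratic time would imply new circuit lower bounds [AB17].

### 1.4 Paper Organization

Section 2 collects notation and standard tools. Section 3 develops the low-rank separation and proves Theorem 1.1. Section 4 proves Theorem 1.2, and Section 5 proves Proposition 1.3.

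## 2 Preliminaries

We use a word RAM with $\Theta(\log N)$-bit words and assume that $N$ is large. Logarithms are binary, and $\widetilde O$ hides powers of $\log N$. After sorting, letters are integers in $[0\,..\,N)$.

**Strings and edit distance.** A *fragment* is a substring together with its position. Edit distance is a metric, it satisfies $\bigl||F|-|G|\bigr|\le\mathsf{ed}(F,G)\le\max\{|F|,|G|\}$, and
$$\mathsf{ed}(F'F'',G)=\min_{G=G'G''}\bigl(\mathsf{ed}(F',G')+\mathsf{ed}(F'',G'')\bigr).\tag{1}$$

**Shortcuts.** Let $s\le N^{1/10}$ be a power of two, and put $g:=s^3$ and $w:=s^5$. A *block* is a length-$w$ fragment of $X$ that starts at a multiple of $w$. A *window* is a fragment of $Y$ of length at most $2w$ whose endpoints are multiples of $g$. There are $O(N^2/s^6)$ block–window pairs. The following reduction is standard.

**Lemma 2.1.** *Let $\alpha\ge3$. Suppose that every block $U$ and window $V$ have a given label with*
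$$\mathsf{ed}(U,V)\le\ell(U,V)\le\alpha\,(\mathsf{ed}(U,V)+g).$$
*Then an alignment of cost at most $\alpha(1+7/s)\,\mathsf{ed}(X,Y)$ can be computed in $O(N^2/s)$ time.*

*Proof.* Let $d:=\mathsf{ed}(X,Y)$. If $d\le N/s$, Ukkonen's algorithm finds an optimal alignment. Otherwise, truncate $X$ to a multiple of $w$ letters and $Y$ to a multiple of $g$ letters. This increases the distance by at most $2w$, and deleting and inserting the removed letters costs at most $2w$.

Form the acyclic graph on the points $(iw,jg)$. Its edges delete a block at cost $w$, insert $g$ letters at cost $g$, or align a block with a window at the cost of their label. Compute a shortest path and expand each of its labeled edges by dynamic programming. This takes $O(N^2/s^6+Nw)$ time.

To bound the cost, cut an optimal alignment of the truncated strings at the block boundaries, and round the cuts in $Y$ down to multiples of $g$. A block $U$ whose piece cost $d_U$ now faces a fragment $V$ with $\mathsf{ed}(U,V)\le d_U+2g$. If $|V|\le2w$, its label is at most $\alpha(d_U+3g)$. Otherwise, deleting $U$ and inserting $V$ costs $w+|V|\le3(|V|-w)\le3\,\mathsf{ed}(U,V)$. The total is at most $\alpha(d+4w+3gN/w)\le\alpha(d+7N/s^2)\le\alpha(1+7/s)d$. ∎

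**Matrices.** Let $\mathcal X$ and $\mathcal Y$ be nonempty sets with at most $N$ elements each. All inner products are averages. Thus $\|q\|^2=\mathbb E_y\,q(y)^2$ for a vector on $\mathcal Y$, and $\|F\|^2=\mathbb E_{x,y}F(x,y)^2$ for a matrix on $\mathcal X\times\mathcal Y$. A matrix acts by $(Fq)(x)=\mathbb E_y F(x,y)q(y)$. Its adjoint is $F^*$, and its operator norm satisfies $\|F\|_{\rm op}\le\|F\|$. We write $F|_{A\times B}$ for $F$ with the entries outside $A\times B$ set to zero.

The *triple product* is $[F_1,F_2,F_3]:=F_1F_2^*F_3$, that is,
$$[F_1,F_2,F_3](x,y)=\mathbb E_{x',y'}\,F_1(x,y')\,F_2(x',y')\,F_3(x',y).$$
Multiplying by a matrix increases $\|\cdot\|$ by at most the operator norm of that matrix. Hence, whenever $\{i,j,l\}=\{1,2,3\}$,
$$\|[F_1,F_2,F_3]\|\le\|F_i\|_{\rm op}\,\|F_j\|\,\|F_l\|.\tag{2}$$

A matrix has *width* $R$ if it is stored as a sum of $R$ outer products $pq^{\mathsf T}$, with $O(\log N)$-bit entries over a common denominator. Restrictions and triple products do not increase the width, and entrywise squaring squares it. Using Gram matrices, these operations take $NR^{O(1)}$ time, as does computing the means and norms of all rows.

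**Theorem 2.2 (Coppersmith [Cop82]; see [Wil14, Lemma 2.3]).** *Over a field with $2^{\operatorname{polylog}n}$ elements, an $n\times n^{0.172}$ matrix and an $n^{0.172}\times n$ matrix can be multiplied in $n^2\operatorname{polylog}n$ arithmetic operations.*

The algorithm is deterministic. By Chinese remaindering, for $\sqrt N\le n\le N$, all entries of a matrix with at most $n$ rows and columns and width at most $n^{0.17}$ can be evaluated exactly in $\widetilde O(n^2)$ time.

**Lemma 2.3 (Listing).** *Let $h\le N^{0.1}$ be a positive integer. Let $G$ be an entrywise nonnegative matrix of width at most $N^{0.1}$ and mean at most $h^{-4}$. In $\widetilde O(N^2/h^2)$ time, we can compute a set of $O(N^2/h^2)$ pairs that contains every pair with $G(x,y)\ge1$.*

*Proof.* Partition the rows and the columns into groups of at most $h$, and sum the stored vectors within each group. Theorem 2.2 then gives the sum of $G$ over every pair of groups. At most $N^2/h^4$ of these sums are at least $1$. Output all entries of the corresponding pairs of groups. ∎

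## 3 The Factor-Three Algorithm

### 3.1 Proof Overview

Fix a threshold $k$. We want to tell pairs at distance at most $k$ from pairs at distance above $(3+\varepsilon)k$. If $(x,y')$, $(x',y')$, and $(x',y)$ are of the first kind, then $(x,y)$ is not of the second kind. In a *triangle game*, three witnesses defend the three close pairs, while a judge holding the distant pair forces a contradiction.

Section 3.3 turns any small game into a low-rank matrix that separates the two kinds of pairs, apart from a few exceptions that a second low-rank matrix identifies. Section 3.4 constructs a game for edit distance. We then evaluate both matrices in $\widetilde O(1)$ amortized time per pair and treat the exceptions by dynamic programming.

### 3.2 Triangle Games

Suppose that some pairs in $\mathcal X\times\mathcal Y$ are called *near* and some are called *far*.

Consider a rooted tree in which every node is either a *terminal* or is owned by one of four players: witness 1, witness 2, witness 3, or the judge. Terminals have no children. An owned node may also have none. A *strategy* for a player is a subtree containing the root, exactly one child of each of its nodes owned by that player, and all children of its other nodes.

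**Definition 3.1.** Such a tree is a *triangle game* if every terminal carries sets $A_0,A_2\subseteq\mathcal X$ and $B_1,B_3\subseteq\mathcal Y$, and the following hold.

- For every near pair $(x,y)$ and every $i\in\{1,2,3\}$, witness $i$ has a strategy all of whose terminals satisfy the $i$-th of the implications
$$x\in A_0\Rightarrow y\in B_1,\qquad y\in B_1\Rightarrow x\in A_2,\qquad x\in A_2\Rightarrow y\in B_3.$$
- For every far pair $(x,y)$, the judge has a strategy all of whose terminals satisfy $x\in A_0$ and $y\notin B_3$.

Our algorithms receive only the tree and its sets. Strategies appear only in the analysis.

### 3.3 Separating Near Pairs from Far Pairs

**Theorem 3.2 (Low-rank separation).** *There is a constant $\kappa$ with the following property. Given a triangle game with $S$ nodes and a number $\beta\in(0,1/2]$ with $\Lambda:=S/\beta\le N$, each of the following tasks takes $\widetilde O(N\Lambda^\kappa)$ deterministic time. All output matrices have width at most $\Lambda^\kappa$.*

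*(a) Compute a matrix $H$ and a nonnegative matrix $G$ of mean at most $\beta$ such that, among the pairs with $G(x,y)<1$, near pairs have $H(x,y)>2$ and far pairs have $H(x,y)\le2$.*

*(b) Either compute a nonnegative matrix $G$ of mean at most $\beta$ that is at least $1$ on all near pairs, or find $x\in\mathcal X$ such that $(x,y)$ is not far for at least $\Lambda^{-\kappa}|\mathcal Y|$ elements $y\in\mathcal Y$.*

*Proof.* Set
$$m:=\lceil96S/\beta\rceil,\qquad P:=54m^2S,\qquad\eta:=\frac{\beta}{5mP},\qquad\theta:=\frac{\eta^4}{3mS}.$$

**Tests.** Let $o$ be the root, and let $\mathcal V$ consist of $o$ and all children of witness nodes. We keep a matrix $Q_v$ for every $v\in\mathcal V$. For any node $v$, let $v_i$ be the last node on the path from $o$ to $v$, inclusive, whose parent belongs to witness $i$. If there is none, let $v_i:=o$. Define the following *test matrices*.

- For a node $v$ of witness $i$, let $E_v:=Q_{v_i}-\sum_{u\text{ child of }v}Q_u$.
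- For a terminal $v$, let
$$E_v^1:=Q_{v_1}|_{A_0\times(\mathcal Y\setminus B_1)},\quad E_v^2:=Q_{v_2}|_{(\mathcal X\setminus A_2)\times B_1},\quad E_v^3:=Q_{v_3}|_{A_2\times(\mathcal Y\setminus B_3)}.$$

Every test matrix has the form $(\sum_uc_uQ_u)|_{A\times B}$ for a nonzero vector $c\in\{-1,0,1\}^{\mathcal V}$.

Fix a near pair and its three strategies. Define $z\in\{0,1\}^{\mathcal V}$ by $z_o:=1$, and $z_u:=1$ if and only if $u$ lies in the strategy of the witness owning its parent. A node $v$ lies in the strategy of witness $i$ exactly when $z_{v_i}=1$. Consequently,
$$\sum_uc_uz_u=0\quad\text{for every test whose rectangle }A\times B\text{ contains the pair.}\tag{3}$$
For a witness node, this says that the strategy contains one child if it contains the node, and no child otherwise. For a terminal, a pair in the rectangle of $E_v^i$ violates the $i$-th implication, so $z_{v_i}=0$.

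**The iteration.** Start with $H=0$ and $Q_v=0$ for all $v$. Repeatedly perform the first applicable step below, and stop after the $m$-th addition.

1. *Add.* If the mean of $Q_o$ is below $1$, add the all-ones matrix to $Q_o$.
2. *Repair.* If a test matrix $E$, with coefficient vector $c$, has a row $q$ with $\|Eq\|^2>\theta\|q\|^2$, put $\Gamma:=(Eq)q^{\mathsf T}/\|q\|^2$ and $|c|:=\sum_uc_u^2$. Subtract $c_u\Gamma/|c|$ from every $Q_u$.
3. *Transfer.* Put $M:=[Q_o,Q_o,Q_o]$. Subtract $M/(3m)$ from $Q_o$ and add it to $H$.

Let $\Phi:=\sum_v\|Q_v\|^2$. An addition increases $\Phi$ by less than $3$. We show inductively that the other steps decrease it, so $\Phi\le3m$ throughout.

In a repair, $\Gamma$ is supported on the rectangle of the test. Hence $\langle\sum_uc_uQ_u,\Gamma\rangle=\langle E,\Gamma\rangle=\|\Gamma\|^2>\theta$, and $\Phi$ drops by $\|\Gamma\|^2/|c|>\theta/S$.

In a transfer, the singular values $\sigma$ of $Q_o$ satisfy $\sigma^2\le3m$. The largest is at least the mean of $Q_o$, hence at least $1$. Each $\sigma$ becomes $\sigma(1-\sigma^2/(3m))$, so $\Phi$ drops by at least $\sum\sigma^4/(3m)\ge1/(3m)$.

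The rounding described below loses at most half of each drop. There are therefore at most $6mS/\theta$ repairs and at most $18m^2$ transfers.

**Near pairs.** By (3), a repair does not change $\sum_vz_vQ_v(x,y)$ for a near pair. A transfer moves value from $Q_o$ to $H$. Thus, at the end,
$$H(x,y)+\sum_vz_vQ_v(x,y)=m\quad\text{for every near pair.}\tag{4}$$

**Far pairs.** Consider the moment just before a transfer. No repair applies, so averaging over the rows $q$ of a test matrix $E$ gives
$$\|E\|_{\rm op}^4\le\|EE^*\|^2=\mathbb E_q\|Eq\|^2\le\theta\|E\|^2\le\theta S\Phi\le\eta^4.$$

For a node $v$, put $M_v:=[Q_{v_1},Q_{v_2},Q_{v_3}]$, so that $M_o=M$. We relate these matrices along the tree.

- If the judge owns $v$, then $M_u=M_v$ for every child $u$.
- If witness $i$ owns $v$, then $M_v-\sum_{u\text{ child of }v}M_u$ is the triple product obtained from $M_v$ by replacing its $i$-th factor with $E_v$.
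- If $v$ is a terminal, $x\in A_0$, and $y\notin B_3$, then $M_v(x,y)$ is the sum of the $(x,y)$ entries of
$$[E_v^1,Q_{v_2},Q_{v_3}],\qquad[Q_{v_1},E_v^2,Q_{v_3}],\qquad[Q_{v_1}|_{\mathcal X\times B_1},Q_{v_2},E_v^3].$$
These three terms cover the intermediate pairs with $y'\notin B_1$, with $y'\in B_1$ and $x'\notin A_2$, and with $y'\in B_1$ and $x'\in A_2$, respectively.

Call the triple products in the last two items the *error matrices* of this transfer. There are at most $3S$ of them. Each has a test matrix as a factor, so by (2) each has norm at most $3m\eta$. Summing the relations over the judge's strategy gives
$$|M(x,y)|\le\sum_{F\text{ error matrix}}|F(x,y)|\quad\text{for every far pair.}\tag{5}$$

**Part (a).** Let $\mathcal E$ collect the error matrices of all transfers, so $|\mathcal E|\le P$. With the final matrices $Q_v$, define
$$G(x,y):=\frac{16S}{m^2}\sum_vQ_v(x,y)^2+P\sum_{F\in\mathcal E}F(x,y)^2.$$
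Its mean is at most $48S/m+(3mP\eta)^2\le\beta$. If $G(x,y)<1$, then Cauchy–Schwarz gives
$$\sum_v|Q_v(x,y)|<m/4\qquad\text{and}\qquad\sum_{F\in\mathcal E}|F(x,y)|<1.$$
For a near pair, (4) yields $H(x,y)>3m/4>2$. For a far pair, (5) yields $H(x,y)\le2$, allowing a total rounding error of $1$.

**Part (b).** Run the iteration until it ends or is about to make its first transfer. If it ends, then $H=0$, so by part (a) the matrix $G$ is at least $1$ on all near pairs.

Otherwise, consider $M$ and the error matrices $F$ of that transfer, and put $\Xi(x,y):=3S\sum_FF(x,y)^2$. The mean of $\Xi$ is at most $(9Sm\eta)^2\le1/8$, and (5) gives $M(x,y)^2\le\Xi(x,y)$ on far pairs. Let $\mu(x):=\mathbb E_yM(x,y)$, and let $\nu(x)$ be the fraction of $y$ for which $(x,y)$ is not far. Splitting the average into far and other pairs and applying Cauchy–Schwarz gives
$$\mu(x)^2\le2\,\mathbb E_y\Xi(x,y)+2\nu(x)\,\mathbb E_yM(x,y)^2.\tag{6}$$
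On the other hand, Jensen's inequality for the spectrum of $Q_o^*Q_o$ gives
$$\|\mu\|^2=\langle\mathbf 1,(Q_o^*Q_o)^3\mathbf 1\rangle\ge\|Q_o\mathbf 1\|^6\ge1.$$
Put $\nu_0:=1/(4(3m)^3)$. Since $\|M\|^2\le(3m)^3$, the right side of (6), with $\nu_0$ in place of $\nu(x)$, has mean at most $3/4$. Hence it is smaller than $\mu(x)^2$ for some $x$. We find such an $x$ by computing these row statistics. By (6), it has $\nu(x)>\nu_0=\Lambda^{-O(1)}$.

**Width and precision.** An addition or repair appends one outer product to the affected matrices. A transfer replaces every left vector $p$ of $Q_o$ by $(I-Q_oQ_o^*/(3m))p$. This increases neither the width of $Q_o$ nor $\|p\|$. So all widths, and the number of steps, are $\Lambda^{O(1)}$.

In a repair, first scale $q$ by a power of two so that $1\le\|q\|<2$. The appended left vector $\pm Eq/(|c|\,\|q\|^2)$ then has norm at most $\|E\|\le\sqrt{3mS}$. After each step, round the new or changed vectors toward zero to multiples of $\tau$, a power of two of size $N^{-C}$ for a large constant $C$. This preserves zeros and does not increase norms. All stored entries are thus at most $\sqrt N\Lambda^{O(1)}$, and a rounding changes a matrix entry by at most $\tau\sqrt N\Lambda^{O(1)}$.

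For large $C$, rounding therefore loses at most half of each drop in $\Phi$. A repair still subtracts $c_u$ times one matrix supported on the test's rectangle. In a transfer, we add to $H$ exactly what leaves $Q_o$. Hence (4) holds exactly, and the rounding errors in an entry of $H$ total at most $1$. Every step, including the search for a row $q$, takes $\widetilde O(N\Lambda^{O(1)})$ time using Gram matrices. ∎

### 3.4 A Game for Edit Distance

We state the game in the generality needed in Section 4. Let $w=2^Lw_0$ with $L\ge1$. Let $\mathcal X$ consist of strings of length $w$, and $\mathcal Y$ of strings of a common length $w'\le2w$. Let $\mathcal F$ be a nonempty family of functions from strings of length at most $2w$ to $[0\,..\,2w]$ that are *Lipschitz*: $|f(u)-f(v)|\le\mathsf{ed}(u,v)$.

For a string $x=u_1\cdots u_b$ cut into pieces of length $w_0$, define
$$D(x,y):=\min_{y=v_1\cdots v_b}\ \sum_{i=1}^b\ \max_{f\in\mathcal F}\bigl(f(v_i)-f(u_i)\bigr).$$
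The pieces $v_i$ may be empty. Concatenating partitions shows that $D(x'x'',y'y'')\le D(x',y')+D(x'',y'')$.

**Lemma 3.3.** *Let $k\ge0$ be an integer and let $\varepsilon\in(0,1]$. Call $(x,y)$ near if $\mathsf{ed}(x,y)\le k$, and far if $D(x,y)>(3+\varepsilon)k$. There is a triangle game with $S\le(2L/\varepsilon)^{O(L)}|\mathcal F|\,w$ nodes. It can be constructed with $O(NS)$ word operations and evaluations of functions in $\mathcal F$.*

*Proof.* Put $\zeta:=\varepsilon/(72L)$ and $\lambda:=1+12\zeta$. A state consists of intervals $I_0,I_1,I_2,I_3$ and integer budgets $k_1,k_2,k_3$. Initially, $I_0=I_2=[0\,..\,w)$, $I_1=I_3=[0\,..\,w')$, and all budgets equal $k$.

**The rules.** There are $L$ rounds. In each round, let $K:=k_1+k_2+k_3$ and $\Delta:=\max\{1,\lfloor\zeta K\rfloor\}$. Then $\Delta-1\le\zeta K$ and $K/\Delta\le2/\zeta$. Put $a_0:=|I_0|/2$. For $i=1,2,3$ in turn, witness $i$ chooses nonnegative multiples $a_i,k_i',k_i''$ of $\Delta$ with
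$$a_i\le|I_i|,\qquad|a_i-a_{i-1}|\le K+\Delta,\qquad k_i'+k_i''\le k_i+4(\Delta-1).$$
There are $O(\zeta^{-3})$ choices. Each $I_i$, including $I_0$, is now cut after its first $a_i$ positions. The judge chooses either all four left parts with budgets $k_i'$, or all four right parts with budgets $k_i''$.

After the last round, the judge chooses $f\in\mathcal F$ and $t\in[0\,..\,2w]$. This leads to a terminal with
$$\begin{aligned}A_0&:=\{x:f(x[I_0])\le t\},&B_1&:=\{y:f(y[I_1])\le t+k_1\},\\A_2&:=\{x:f(x[I_2])\le t+k_1+k_2\},&B_3&:=\{y:f(y[I_3])\le t+k_1+k_2+k_3\}.\end{aligned}$$
The bounds on the size and the construction follow.

**The witnesses.** Let $(x,y)$ be near, and write $(s_0,s_1,s_2,s_3):=(x,y,x,y)$. Witness $i$ maintains
$$\mathsf{ed}(s_{i-1}[I_{i-1}],s_i[I_i])\le k_i.$$
Given any legal $a_{i-1}$, equation (1) provides a cut $a^*$ of $I_i$ whose two sides have distances $d'$ and $d''$ with $d'+d''\le k_i$. Comparing lengths gives $|a^*-a_{i-1}|\le d'\le K$.

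The witness rounds $a^*$ down to a multiple of $\Delta$, which increases each distance by at most $\Delta-1$. It then rounds both distances up to multiples of $\Delta$ and announces them as budgets. This move is legal and preserves the invariant on both sides. At a terminal, the $i$-th implication holds because $f$ is Lipschitz.

**The judge.** Let $(x,y)$ be far. With $j$ rounds remaining, the judge maintains
$$D(x[I_0],y[I_3])>\lambda^jK.$$
This holds initially because $3\lambda^L\le3e^{\varepsilon/6}\le3+\varepsilon$. After any legal moves, the total budgets of the two sides satisfy $K'+K''\le K+12(\Delta-1)\le\lambda K$. By subadditivity of $D$, one side satisfies the invariant for $j-1$, and the judge chooses it.

At the end, $x[I_0]$ is a single piece, so some $f$ satisfies $f(y[I_3])-f(x[I_0])>K$. The judge chooses this $f$ and $t:=f(x[I_0])$. Then $x\in A_0$ and $y\notin B_3$. ∎

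### 3.5 The Bound on the Approximation Factor

Let $\gamma>0$ be a small absolute constant. Use the blocks and windows of Section 2 with
$$s:=2^{\lfloor\gamma\log N/\log\log N\rfloor},\qquad\varepsilon:=\frac1{2\log N},\qquad w_0:=1,\qquad L:=\log w.$$

**Choosing the functions.** For integers $0\le t<q\le\lceil2w\log N\rceil+1$, let $f_{q,t}(v)$ be the edit distance from the one-letter string $t$ to $v$ with all letters reduced modulo $q$. Identifying letters cannot increase edit distance, so these functions are Lipschitz. Let $\mathcal F$ consist of all of them.

Consider a letter $u$ and a string $v$ with $|v|\le2w$. The product of the nonzero differences $|u-v[j]|$ is below $N^{2w}$. Since $\operatorname{lcm}(1,\dots,n)\ge2^{n-1}$, some allowed $q$ does not divide this product. For this $q$ and $t:=u\bmod q$, the letter $t$ occurs in the reduced string exactly when $u$ occurs in $v$. Hence $f_{q,t}(u)=0$ and $f_{q,t}(v)=\mathsf{ed}(u,v)$. By (1), we obtain $D=\mathsf{ed}$.

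**Computing the labels.** For all $w',k\in\{0,g,2g,\dots,2w\}$, let $\mathcal X$ be the blocks and $\mathcal Y$ the windows of length $w'$. Apply Lemma 3.3 and Theorem 3.2(a) with $\beta:=w^{-2}$, and evaluate all entries of $H$ and $G$.

If $G(U,V)\ge1$, compute the exact distance and *accept* the pair if it is at most $k$. Otherwise, accept the pair if $H(U,V)>2$. Every pair at distance at most $k$ is accepted, and every accepted pair has distance at most $(3+\varepsilon)k$.

Label each pair by $(3+\varepsilon)k$ for the least $k$ at which it is accepted. These labels satisfy Lemma 2.1 with $\alpha=3+\varepsilon$. The approximation factor is $(3+\varepsilon)(1+7/s)\le3+1/\log N$.

### 3.6 Running Time and the Resulting Theorem

We have $L\le5\gamma\log N/\log\log N$ and $2L/\varepsilon\le\log^3N$. Therefore $S$ and $\Lambda$ are $N^{O(\gamma)}$, with an absolute constant in the exponent.

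There are $O(s^4)$ choices of $(w',k)$. For each, the sets $\mathcal X$ and $\mathcal Y$ have $n=O(N/s^3)$ elements, and constructing the game and the matrices takes $N^{1+O(\gamma)}$ time. For small $\gamma$, the widths are at most $n^{0.17}$, so evaluation takes $\widetilde O(n^2)$ time. At most $\beta n^2$ pairs need an exact distance, which takes $O(n^2)$ time in total.

Including Lemma 2.1, the running time is
$$\widetilde O(N^2/s^2)+N^{1+O(\gamma)}+O(N^2/s)=N^{2-\Omega(1/\log\log N)}.$$
This proves Theorem 1.1. ∎

## 4 The Truly Subquadratic Algorithm

Fix $1\le J\le\log\log N$ and a small absolute constant $\gamma>0$. Put
$$L:=5\left\lfloor\frac{\gamma\log N}{\log\log N}\right\rfloor,\qquad w_j:=2^{jL},\qquad W:=w_J\le N^{5\gamma}.$$
A *$j$-block* is a length-$w_j$ fragment of $X$ that starts at a multiple of $w_j$.

### 4.1 Centers and Anchors

Stage $j$ produces a set $\mathcal C_j$ of $O(W^7)$ *centers*. These are strings of length at most $2w_j$, and they always include the empty string. The *radius* of a $j$-block $U$ is
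$$r_j(U):=\min_{C\in\mathcal C_j}\mathsf{ed}(U,C)\le w_j.$$

The stages also add pairs of fragments to a common list $\mathcal L$. A pair $(U,V)$ of fragments is *anchored* if some $(U^\circ,V^\circ)\in\mathcal L$ has $U^\circ$ inside $U$ and $V^\circ$ inside $V$. Anchored pairs will be rare enough to evaluate exactly.

**Invariant.** *After stage $j$, if $U$ is a $j$-block, $V$ is a fragment of $Y$, and $(U,V)$ is not anchored, then*
$$r_j(U)\le(7j+1)\,\mathsf{ed}(U,V).\tag{7}$$

This is automatic when $\mathsf{ed}(U,V)\ge w_j$. So only pairs at distance below $w_j$ matter, and these have $|V|\le2w_j$.

In stage $0$, the nonempty centers are the letters that occur at least $N/W^5$ times in $Y$. Add to $\mathcal L$ every pair of equal letters of $X$ and $Y$ whose letter is not a center. There are at most $N^2/W^5$ such pairs, and (7) holds.

We now describe stage $j+1$, writing $w:=w_{j+1}$. A $(j+1)$-block $U$ consists of $j$-blocks $U_1,\dots,U_b$, where $b=2^L$. Let $C_i\in\mathcal C_j$ be a center nearest to $U_i$, and define
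$$Z(U):=C_1\cdots C_b,\qquad\rho(U):=\sum_ir_j(U_i)\le w.$$
If $(U,V)$ is not anchored, cut $V$ optimally using (1). None of the resulting $b$ pairs is anchored, so
$$\rho(U)\le(7j+1)\,\mathsf{ed}(U,V).\tag{8}$$

### 4.2 Finding Temporary Centers

We use Lemma 3.3 with pieces of length $w_j$, with $\varepsilon=1$, and with $\mathcal F:=\{\mathsf{ed}(C,\cdot):C\in\mathcal C_j\}$. Choosing the function of $C_i$ for the $i$-th piece shows that $D(U,V)\ge\mathsf{ed}(Z(U),V)-\rho(U)$. Hence
$$(U,V)\text{ is not far at threshold }k\quad\Longrightarrow\quad\mathsf{ed}(Z(U),V)\le\rho(U)+4k.\tag{9}$$

Start a set $\mathcal T$ of *temporary centers* with the empty string. Process every triple of nonnegative integers $w'\le2w$, $k\le w$, and $\rho\le w$ as follows. Let $\mathcal X$ be the $(j+1)$-blocks with $\rho(U)=\rho$, and let $\mathcal Y$ be all length-$w'$ fragments of $Y$. While both sets are nonempty, apply Theorem 3.2(b) with $\beta:=W^{-16}$.

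- If it returns a block $U$, add $Z(U)$ to $\mathcal T$. Compute the distances from $Z(U)$ to all fragments in $\mathcal Y$, and remove those at distance at most $\rho+4k$.
- If it returns a matrix $G$, apply Lemma 2.3 with $h:=W^4$, add the resulting pairs to $\mathcal L$, and finish this triple.

By (9), the first case removes at least a $\Lambda^{-\kappa}$ fraction of $\mathcal Y$. It therefore occurs $O(\Lambda^\kappa\log N)$ times per triple.

Consider a pair $(U,V)$ at distance $k<w$ and the triple $(|V|,k,\rho(U))$. If $V$ is never removed, the pair is near and enters $\mathcal L$. Thus
$$(U,V)\in\mathcal L\qquad\text{or}\qquad\mathsf{ed}(T,V)\le\rho(U)+4k\ \text{ for some }T\in\mathcal T.\tag{10}$$

### 4.3 Thinning the Centers

The bound on $|\mathcal T|$ is polynomial in $|\mathcal C_j|$, so using $\mathcal T$ in the next stage would make the sizes explode. We select a subset instead.

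Compute the distances from every temporary center to all $(j+1)$-blocks and to all fragments of $Y$ of length at most $2w$. Let $T(U)\in\mathcal T$ be nearest to $U$. Start $\mathcal C_{j+1}$ with the empty string. For each $r\in[0\,..\,w]$, do the following.

1. Declare all these fragments of $Y$ to be *$r$-uncovered*.
2. Scan $T\in\mathcal T$. If at least $N/W^5$ of the $r$-uncovered fragments lie within distance $r$ of $T$, add $T$ to $\mathcal C_{j+1}$ and declare those fragments *$r$-covered*.
3. Add to $\mathcal L$ every pair $(U,V)$ for which $V$ is still $r$-uncovered and $\mathsf{ed}(T(U),V)\le r$.

There are at most $(2w+1)N$ fragments, so each $r$ contributes at most $(2w+1)W^5$ centers. Hence $|\mathcal C_{j+1}|=O(W^7)$. After the scan, each $T$ has fewer than $N/W^5$ uncovered fragments within distance $r$. So the third step adds $O(N^2/W^4)$ pairs over all $r$.

### 4.4 The Bound on the Approximation Factor

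**The invariant is preserved.** Let $(U,V)$ be unanchored after stage $j+1$, with $k:=\mathsf{ed}(U,V)<w$. By (10) and the triangle inequality, $\mathsf{ed}(T(U),U)\le\rho(U)+5k$. Consequently,
$$\mathsf{ed}(T(U),V)\le r:=\rho(U)+6k.$$
If $r>w$, then $r_{j+1}(U)\le w<r$. Otherwise, $V$ is $r$-covered, since the pair was not added to $\mathcal L$. Some center then lies within distance $r$ of $V$, and so within $r+k$ of $U$. In both cases, (8) gives
$$r_{j+1}(U)\le\rho(U)+7k\le(7(j+1)+1)\,k.$$

**The labels.** After stage $J$, use the blocks and windows of Section 2 with $s:=W^{1/5}$. Label every anchored block–window pair by its exact distance. For any other pair, let $C\in\mathcal C_J$ be nearest to $U$, and use the label $r_J(U)+\mathsf{ed}(C,V)$. By (7),
$$\mathsf{ed}(U,V)\le r_J(U)+\mathsf{ed}(C,V)\le\mathsf{ed}(U,V)+2r_J(U)\le(14J+3)\,\mathsf{ed}(U,V).$$
Lemma 2.1 gives the approximation factor $(14J+3)(1+7/s)\le14J+4$.

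### 4.5 Running Time and the Resulting Theorem

Every game has $S\le(2L)^{O(L)}W^{O(1)}=N^{O(\gamma)}$ nodes. The constants are independent of the stage because $|\mathcal C_j|=O(W^7)$. Thus $\Lambda^\kappa$ and $|\mathcal T|$ are $N^{O(\gamma)}$, and Lemma 2.3 applies when $\gamma$ is small. Building the games, applying Theorem 3.2, and computing all distances to centers and temporary centers take $N^{1+O(\gamma)}$ time in total.

Each stage calls Lemma 2.3 $O(W^3)$ times, for a total of $\widetilde O(N^2/W^5)$ time and output. Together with the thinning step, this gives $|\mathcal L|=O(JN^2/W^4)$, and the list is produced in $\widetilde O(N^2/W^4)$ time.

A listed pair lies in at most one final block and in $O(s^4)\le O(W)$ windows. Enumerating the anchored block–window pairs and computing their distances therefore takes $O(|\mathcal L|\,W^3)=\widetilde O(N^2/W)$ time. Every other label is a table lookup.

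Including Lemma 2.1, the running time is
$$N^{1+O(\gamma)}+\widetilde O(N^2/s)=N^{2-\Omega(J/\log\log N)}.$$
For $J=\lfloor\log\log N\rfloor$, this is truly subquadratic. This proves Theorem 1.2. ∎

## 5 Metric Weight Functions

*Proof of Proposition 1.3.* Take $X=a_0\cdots a_{n-1}$ and $Y=b_0\cdots b_{n-1}$ with $2n$ distinct letters, and give every edit cost $1$. The distance is $n$, so the algorithm returns a value of at least $n$.

Suppose it makes fewer than $n^2/(32\alpha^2)$ queries. Then, for some integer $0\le t<n/(8\alpha)$, it queries fewer than $n/(4\alpha)$ of the pairs $\{a_i,b_{i+t}\}$. Lower the cost of all unqueried pairs of this form to $1/(4\alpha)$. These pairs form a matching, so every triangle still has two sides of length $1$, and the costs remain a metric.

The algorithm returns the same value on the modified instance. But aligning $a_i$ with $b_{i+t}$ now costs at most $2t+n/(4\alpha)+n/(4\alpha)<n/\alpha$, a contradiction. ∎

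## References

- [AB17] A. Abboud, A. Backurs. Towards hardness of approximation for polynomial time problems. ITCS 2017.
- [ACW16] J. Alman, T. M. Chan, R. Williams. Polynomial representations of threshold functions and algorithmic applications. FOCS 2016.
- [AKO10] A. Andoni, R. Krauthgamer, K. Onak. Polylogarithmic approximation for edit distance and the asymmetric query complexity. FOCS 2010.
- [AN20] A. Andoni, N. S. Nosatzki. Edit distance in near-linear time: it's a constant factor. FOCS 2020.
- [And20] A. Andoni. Simple constant-factor approximation to edit distance. Manuscript, 2020.
- [BES06] T. Batu, F. Ergün, S. C. Sahinalp. Oblivious string embeddings and edit distance approximations. SODA 2006.
- [BI15] A. Backurs, P. Indyk. Edit distance cannot be computed in strongly subquadratic time (unless SETH is false). STOC 2015.
- [CDGKS18] D. Chakraborty, D. Das, E. Goldenberg, M. Koucký, M. Saks. Approximating edit distance within constant factor in truly sub-quadratic time. FOCS 2018.
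- [CFH+21] K. Cheng, A. Farhadi, M. Hajiaghayi, Z. Jin, X. Li, A. Rubinstein, S. Seddighin, Y. Zheng. Streaming and small space approximation algorithms for edit distance and longest common subsequence. ICALP 2021.
- [Cop82] D. Coppersmith. Rapid multiplication of rectangular matrices. SIAM J. Comput., 1982.
- [DKK26] D. Das, E. Kipouridis, T. Kociumaka. Metric weighted edit distance: $(3+\varepsilon)$-approximation in $\widetilde O_\varepsilon(N^{1.6})$ time. arXiv:2609.20796.
- [FK99] A. Frieze, R. Kannan. Quick approximation to matrices and applications. Combinatorica, 1999.
- [Gor26] E. Gorbachev. Factor three approximation for edit distance. arXiv:2610.01311.
- [GRS20] E. Goldenberg, A. Rubinstein, B. Saha. Does preprocessing help in fast sequence comparisons? STOC 2020.
- [KS23] M. Koucký, M. Saks. Simple, deterministic, fast (but weak) approximations to edit distance and Dyck edit distance. SODA 2023.
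- [KW90] M. Karchmer, A. Wigderson. Monotone circuits for connectivity require super-logarithmic depth. SIAM J. Discrete Math., 1990.
- [LS07] L. Lovász, B. Szegedy. Szemerédi's lemma for the analyst. Geom. Funct. Anal., 2007.
- [LV88] G. M. Landau, U. Vishkin. Fast string matching with $k$ differences. J. Comput. Syst. Sci., 1988.
- [MR26] X. Mao, A. Rubinstein. Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time. STOC 2026.
- [MTW26] E. Mader, B. Tavasoli, J. Wang. A strongly subquadratic $(3+\varepsilon)$-approximation for weighted edit distance over arbitrary metrics. arXiv:2609.14873.
- [OAI26] OpenAI. An almost-linear approximation scheme for edit distance. Preprint, github.com/openai/math, 2026.
- [Ukk85] E. Ukkonen. Algorithms for approximate string matching. Information and Control, 1985.
- [Val15] G. Valiant. Finding correlations in subquadratic time, with applications to learning parities and the closest pair problem. J. ACM, 2015.
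- [WF74] R. A. Wagner, M. J. Fischer. The string-to-string correction problem. J. ACM, 1974.
- [Wil14] R. Williams. New algorithms and lower bounds for circuits with linear threshold gates. STOC 2014; arXiv:1401.2444.
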